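\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\operatorname{f.p.}\!\int}

\title{Spectral Stability of Periodic Waves and Nonlinear Validity of the Whitham Modulation Equations for the Generalized Korteweg-de Vries Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study periodic traveling waves of the generalized Korteweg-de Vries equation, for any smooth nonlinearity and any amplitude. Johnson and Zumbrun proved, under a nondegeneracy assumption, that the Whitham system governs the spectrum of such a wave near the origin. We show that the coefficients of this system decide the stability of the whole spectrum: a wave $u$ with period $T$ and oscillator energy $E$ is spectrally stable in $L^2(\R)$ if and only if the quartic polynomial $Q(s)=\partial_E\int_0^T(u-s)^4dx$ is nonnegative. No nondegeneracy is assumed. We then justify the Whitham system at the nonlinear level. Any smooth solution of it, with gradient in $H^\infty$ and values in a compact set of stable, strictly hyperbolic waves, describes exact solutions to all orders in the modulation parameter $\eps$, on its whole time interval of length $O(1/\eps)$. Stability and strict hyperbolicity are automatic for the KdV equation and for all defocusing odd powers.
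\end{abstract}

\section{Introduction}

Whitham's modulation theory \cite{W} predicts both the stability of periodic dispersive waves and the evolution of slowly varying wave trains. We examine these two predictions for the generalized Korteweg-de Vries (gKdV) equation
\begin{equation}\label{gkdv}
u_t=u_{xxx}+f(u)_x,\qquad x\in\R,
\end{equation}
where $f\in C^\infty(\R)$ is arbitrary. In particular, the equation need not be integrable.

Building on Bronski and Johnson \cite{BrJ}, Johnson and Zumbrun \cite{JZ} showed that the leading part of the periodic Evans function at the origin is the dispersion relation of the Whitham system, provided a certain Jacobian is nonzero. Hyperbolicity of that system is therefore necessary for spectral stability, and strict hyperbolicity gives stability near the origin. See \cite{JZB} for a second proof and \cite{BNR} for general Hamiltonian systems. Stability to co-periodic perturbations is also well understood \cite{BrJK,BMR}. To our knowledge, stability of the \emph{whole} spectrum has been proved only in integrable cases \cite{BD,DN} and at small amplitude \cite{HK,ARS}. For other waves, Bronski, Hur and Marangell \cite{BHM} give an index for bifurcations from the imaginary axis, which they evaluate numerically.

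Whether solutions of the Whitham system describe solutions of \eqref{gkdv} was posed as an open problem in \cite{JZ}. For KdV, inverse scattering produces modulated waves from special classes of data \cite{LL,DVZ}. Near a single wave, the linearized dynamics are described by Rodrigues \cite{R} for KdV and by Audiard, Rodrigues and Sun \cite{ARS} under spectral hypotheses. Bukieda and de Rijk \cite{BdR} recently proved the nonlinear stability of a cnoidal wave of KdV under localized perturbations. The general approximation theorems that we know for dispersive equations, such as \cite{DS,BKZ}, concern plane waves which become constant in polar coordinates.

The purpose of this paper is to treat both questions. Let $u$ be a periodic wave, $T$ its period and $E$ the energy of its profile equation. Theorem \ref{spectral} states that $u$ is spectrally stable if and only if
\begin{equation}\label{crit}
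Q(s):=\partial_E\int_0^T(u(x)-s)^4\,dx\ \ge\ 0\qquad\text{for all }s\in\R .
\end{equation}
It also shows that every unstable wave is either modulationally or co-periodically unstable. As an application, all periodic waves are stable when $f'''\le0$. Theorem \ref{nonlinear} states that a smooth solution of the Whitham system, passing through stable and strictly hyperbolic waves, is followed by exact solutions of \eqref{gkdv}. The modulation need not be small or analytic, and its time interval is not shortened.

The first proof counts the zeros of the discriminant of the Floquet multipliers. Such counts for third order operators go back to McKean \cite{McK} and Badanin and Korotyaev \cite{BK}, and the sign of this discriminant on the imaginary axis is used in \cite{BHM}. Our main observation is that positivity of $Q$ forces all but two of these zeros to be real. The second proof combines a high order approximate solution with a linear estimate, as is familiar from boundary layer theory \cite{GG}. We measure perturbations modulo a phase modulation, following \cite{R,ARS,BdR}. The role played in \cite{BdR} by a higher conserved energy of KdV is taken here by a quadratic form built from Bloch eigenfunctions.

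In Section \ref{s:waves} we introduce the waves and the Whitham system and study $Q$. Section \ref{s:evans} proves the stability criterion. In Section \ref{s:slow} we construct and justify the slow modulation approximation. Section \ref{s:disc} lists what remains open.

\section{Periodic Solutions and the Whitham System}\label{s:waves}

The profile of a traveling wave $u(x+ct)$ of \eqref{gkdv} satisfies
\begin{equation}\label{quad}
\tfrac12u'^2=E-V(u),\qquad V(u)=F(u)-au-\tfrac c2u^2,\quad F'=f .
\end{equation}
A periodic wave always means a nonconstant one. It oscillates between two simple zeros $u_-<u_+$ of $E-V$, and belongs to a smooth family parametrized by $w=(a,E,c)$. We normalize $u(0)=u_-$ and let $T$ be the least period. Then $u$ is even, and the only zeros of $u'$ modulo $T$ are the simple zeros $0$ and $T/2$. Put $k=1/T$, $M=\int_0^Tu\,dx$ and $P=\int_0^Tu^2dx$.

For smooth $\varphi$, the finite part $\fp\varphi\,u'^{-2}dx$ is the constant term, as $\delta\to0$, of the integral with the $\delta$-neighborhoods of the zeros of $u'$ removed. It is taken over one period. The fundamental theorem of calculus holds for $\fp(\varphi/u')'dx$, since the excisions contribute no constant term.

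Let $\delta u$ be the variation of $u$ in a direction $(\delta a,\delta E,\delta c)$, and set $p(s)=\delta E+s\,\delta a+\frac12s^2\delta c$. By \eqref{quad}, $(\delta u/u')'=p(u)/u'^2$. Moreover $\delta u/u'$ changes by $-\delta T$ over a period. Integrating by parts gives
\begin{equation}\label{ell}
\delta\int_0^T\varphi(u)\,dx=\ell(\varphi p),\qquad\text{where}\quad \ell(\varphi):=-\fp\frac{\varphi(u)}{u'^2}\,dx .
\end{equation}
In particular $\ell(\varphi)=\partial_E\int_0^T\varphi(u)dx$, and
\[
Q(s)=\ell\big((u-s)^4\big)=T_Es^4-4M_Es^3+6P_Es^2-4P_as+2P_c .
\]
We call $Q$ \emph{positive definite} if $\ell(e^4)>0$ for every nonzero affine function $e$. This means that $Q>0$ on $\R$ and $T_E>0$.

In slow variables $(\tau,X)$, the Whitham system of \cite{JZ}, written in the fixed frame, is
\begin{equation}\label{whitham}
\partial_\tau\mathbf m(w)=\partial_X\mathbf j(w),\qquad \mathbf m=(k,kM,kP),\quad \mathbf j=(kc,\ kcM+a,\ kcP-2E).
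\end{equation}
Equivalently, $(\partial_\tau-c\partial_X)(T,M,P)=T\partial_X(-c,a,-2E)$. Let $\PP$ be the space of polynomials of degree at most two, and define $B:\PP\to\PP$ by
\[
(Bp)(s)=-\tfrac12\,\ell\big(p(u)(s-u)^2\big).
\]
By \eqref{ell}, system \eqref{whitham} takes the form
\begin{equation}\label{whitham2}
B(\partial_\tau-c\partial_X)p=T\partial_Xp,\qquad p(s)=E+as+\tfrac c2s^2,
\end{equation}
and $2\det B$ is the Jacobian $\{T,M,P\}_{a,E,c}=\det\partial(T,M,P)/\partial(a,E,c)$. We call the system \emph{hyperbolic} if the eigenvalues of $B$ are real, and \emph{strictly hyperbolic} if they are also distinct and nonzero.

\begin{lemma}\label{cases}
The polynomial $Q$ is not identically zero, and exactly one of the following holds.
\begin{itemize}
\item[(I)] $Q$ changes sign, and $B$ has a pair of nonreal eigenvalues.
\item[(II)] $Q\le0$, the eigenvalues of $B$ are real, and the form $p\mapsto\ell(p^2)$ is negative definite on a plane in $\PP$.
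\item[(III)] $Q\ge0$, this form is positive definite on a plane in $\PP$, and $B$ has eigenvalues $\beta_1\le\beta_2<0<\beta_3$. They are distinct if and only if $Q$ is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p_*=(u-u_-)(u_+-u)$. Since $p_*/u'^2$ is smooth and positive, $\ell(p_*\varphi)<0$ for every nonzero polynomial $\varphi$ that is nonnegative on $[u_-,u_+]$.

Consider the binary quartic form $e\mapsto\ell(e^4)$ on the plane of affine functions. Its mixed derivative in the directions $u-u_-$ and $u_+-u$ is $12\ell(p_*e^2)$, which is negative definite. By Rolle's theorem, a directional derivative of a product of real linear binary forms is again such a product, or zero. Hence the quartic form is nonzero and has a definite quadratic factor.

Diagonalizing the two quadratic factors simultaneously, we find a basis $e_1,e_2$ with
\[
\ell\big((x_1e_1+x_2e_2)^4\big)=(x_1^2+x_2^2)(\alpha_1x_1^2+\alpha_2x_2^2),\qquad(\alpha_1,\alpha_2)\ne(0,0).
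\]
After a common rescaling, $e_1(s)e_2(u)-e_2(s)e_1(u)=\pm(s-u)$. Put $\gamma=(\alpha_1+\alpha_2)/6$. In the basis $e_1^2,e_1e_2,e_2^2$, the form $\ell(p^2)$ and the operator $B$ have the matrices
\[
\begin{pmatrix}\alpha_1&0&\gamma\\0&\gamma&0\\\gamma&0&\alpha_2\end{pmatrix}
\qquad\text{and}\qquad
-\frac12\begin{pmatrix}\gamma&0&\alpha_2\\0&-2\gamma&0\\\alpha_1&0&\gamma\end{pmatrix}.
\]
So $B$ has the eigenvalues $\gamma$ and $-\frac12(\gamma\pm\sqrt{\alpha_1\alpha_2})$. The three cases are $\alpha_1\alpha_2<0$, then $\alpha_1,\alpha_2\le0$, and then $\alpha_1,\alpha_2\ge0$. In the last two, the plane is spanned by $e_1e_2$ and an $e_j^2$ with $\alpha_j\neq0$. In the last one, $\ell(p_*^2)<0$ forces $\gamma^2>\alpha_1\alpha_2$, which gives the signs of the $\beta_j$.
\end{proof}

We shall need to deform the nonlinearity. An affine change of $u$, with the corresponding change of $f$, preserves the function $f'(u(x))-c$ and the sign properties of $Q$. So we may take $u_\pm=\pm1$ and write
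\begin{equation}\label{density}
u'^2=(1-u^2)\,g(u)^{-2/3},
\end{equation}
with $g$ smooth and positive on $[-1,1]$. Every such $g$ comes from a periodic wave of some equation \eqref{gkdv}. The choice $g=1$ is the \emph{harmonic wave} $u=-\cos x$, with $f'-c=1$ and $T=2\pi$. Its functional is
\[
\ell_0(\varphi)=\partial_E\Big|_{E=1/2}\int_0^{2\pi}\varphi(\sqrt{2E}\cos x)\,dx=\int_0^{2\pi}\varphi''(\cos x)\sin^2x\,dx,
\]
and its quartic is $Q_0=12\pi s^2+3\pi$. For general $g$, substitute $u=-\cos\theta$, $\theta'=g(u)^{-1/3}$, in \eqref{ell}. This change of variable is odd about each zero of $u'$, so it preserves finite parts. We obtain
\begin{equation}\label{linear}
\ell(\varphi)=\ell_0(g\varphi)=2\int_{-1}^1(g\varphi)''\sqrt{1-u^2}\,du .
\end{equation}
Thus $Q$ depends linearly on $g$.

\section{Evans Function Calculations}\label{s:evans}

In the frame of the wave, the linearized equation is $v_t=Av$, where
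\[
A=-\partial_x\LL,\qquad \LL=-\partial_x^2-q,\qquad q=f'(u)-c,\qquad \LL u'=0 .
\]
The wave is \emph{spectrally stable} if the spectrum of $A$ on $L^2(\R)$ is imaginary. Write $Av=\lambda v$ as a system for $(v,v',h)$, with $h=-\LL v$. Let $\MM(\lambda)$ be its monodromy matrix, and let $\rho_1,\rho_2,\rho_3$ be the eigenvalues of $\MM(\lambda)$, called multipliers. The Evans function and the discriminant are
\[
D(\lambda,\kappa)=\det(\MM(\lambda)-e^{i\kappa}I),\qquad \Delta(\lambda)=\prod_{i<j}(\rho_i-\rho_j)^2 .
\]
Both are entire in $\lambda$. The zeros of $D(\cdot,\kappa)$ are the eigenvalues of $A$, with algebraic multiplicity, under the condition $v(x+T)=e^{i\kappa}v(x)$. Their union over $\kappa\in\R$ is the spectrum on $L^2(\R)$; see \cite{G}.

We have $\det\MM=1$ and $\MM(\bar\lambda)=\overline{\MM(\lambda)}$. Since $q$ is even, $\MM(-\lambda)$ is similar to $\MM(\lambda)^{-1}$. Hence $\Delta=\prod_{i<j}(\rho_i/\rho_j+\rho_j/\rho_i-2)$ is even, and real on both axes. For real $\lambda$, $\Delta<0$ exactly when two multipliers are nonreal. For imaginary $\lambda$, the multipliers are invariant under $\rho\mapsto1/\bar\rho$. Then either all three are unimodular and $\Delta\le0$, or exactly one is and $\Delta>0$.

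We begin with low and high frequencies. To any function $v$ we attach its Wronskian
\[
y=u'v'-u''v=u'^2(v/u')' .
\]

\begin{lemma}\label{low}
For $\lambda\ne0$, $\MM(\lambda)$ is similar to $I+\lambda B(\lambda)$, where $B(\lambda)$ is entire in $\lambda$, smooth in $w$, and $B(0)=B$.
\end{lemma}

\begin{proof}
If $Av=\lambda v$, then $y'=u'h$ and $h'=\lambda v$. Hence the polynomial
\[
p(s;x)=y+h\,(s-u)+\frac{\lambda v}{2u'}(s-u)^2\qquad\text{satisfies}\qquad \partial_xp(s;x)=\frac{\lambda y}{2u'^2}(s-u)^2 .
\]
Let $x_0=T/4$. For $\lambda\neq0$, the map $v\mapsto p:=p(\cdot\,;x_0)$ is an isomorphism from the solution space onto the complexification of $\PP$. It turns the monodromy into
\[
p\mapsto p(\cdot\,;x_0+T)=p+\lambda B(\lambda)p,\qquad B(\lambda)p:=\frac12\fp_{x_0}^{x_0+T}\frac{y\,(s-u)^2}{u'^2}\,dx .
\]
Fix $p$. The function $\tilde v=v-\lambda^{-1}p''u'$ has the same $y$ and $h$ as $v$. It solves $A\tilde v=\lambda\tilde v+p''u'$ with data at $x_0$ independent of $\lambda$. So $y$ and $h$ are entire in $\lambda$ and smooth in $w$. At $\lambda=0$ we have $h'=p''u'$ and $y'=u'h$, so that
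\begin{equation}\label{yh}
y=p(u),\qquad h=p'(u)\qquad(\lambda=0).
\end{equation}
This gives $B(0)=B$.
\end{proof}

In particular $D(\lambda,\kappa)=\det(\lambda B-i\kappa I)+O(|\lambda|^4+\kappa^4)$. In view of \eqref{whitham2}, this is the main theorem of \cite{JZ}.

\begin{lemma}\label{high}
Let $z_1,z_2,z_3$ be the cube roots of $\lambda$. As $|\lambda|\to\infty$, the multipliers can be labeled so that $\rho_j=\exp(Tz_j+O(|\lambda|^{-1/3}))$, uniformly for bounded $T$ and $\|q\|_\infty$.
\end{lemma}

\begin{proof}
With $z=z_1$, the vector $Y=(v,v'/z,h/z^2)$ solves $Y'=(z\Pi+O(1/|z|))Y$, where $\Pi$ is a cyclic permutation matrix. If $e^{T\zeta}$ is a multiplier, then $\zeta$ is an eigenvalue of an $O(1/|z|)$ perturbation of the normal operator $z\Pi-\partial_x$ on $L^2(\R/T\Z)^3$. So $T\zeta$ lies, modulo $2\pi i$, in one of three disks of radius $O(1/|z|)$ centered at the $Tz_j$. The same holds for $\sigma q$, $0\le\sigma\le1$. Following the multipliers continuously from $\sigma=0$ gives the labeling.
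\end{proof}

Next we consider co-periodic perturbations. The following lemma is a variant of the index counts in \cite{BrJK,BMR}. We give a proof that covers degenerate waves. Write $(v,\varphi)=\int_0^Tv\bar\varphi\,dx$.

\begin{lemma}\label{coper}
In case {\rm(III)}, $(\LL v,v)>0$ for every nonzero $T$-periodic $v\in H^1$ orthogonal to $1,u,u'$, and $D(\lambda,0)\ne0$ for $\lambda>0$. In case {\rm(II)}, $D(\lambda,0)=0$ for some $\lambda>0$.
\end{lemma}

\begin{proof}
It suffices to consider real $T$-periodic functions. We may take them smooth, because constrained minimizers of the Rayleigh quotient are smooth. Put $[y,\tilde y]=\fp y\tilde y\,u'^{-2}dx$. The identity $v'^2-qv^2=y^2/u'^2+(v^2u''/u')'$ and an integration by parts give
\begin{equation}\label{gs}
(\LL v,v)=[y,y],\qquad [y,1]=0,\qquad [y,u]=-(v,1),\qquad [y,u^2]=-2(v,u).
\end{equation}
Clearly $[y,y]>0$ if $y\neq0$ vanishes at $0$ and $T/2$. If $v$ is odd then so is $y$. Thus $\LL$ is positive on odd functions orthogonal to $u'$.

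Identify $p\in\PP$ with $p(u)$, so that $[p,p]=-\ell(p^2)$. Let $\PP^\perp$ be the orthogonal space of $\PP$ for $[\cdot,\cdot]$ among even functions. Let $\mathcal X$ be the space of even $v$ with $(v,1)=(v,u)=0$. By \eqref{gs}, $v\mapsto y$ maps $\mathcal X$ injectively into $\PP^\perp$. It is onto: for $y\in\PP^\perp$, the function $y/u'^2$ has an odd periodic primitive with at most simple poles, and we multiply this primitive by $u'$.

In case (III), $[\cdot,\cdot]$ is negative definite on a plane $\PP_-\subset\PP$. Suppose $0\ne y\in\PP^\perp$ and $[y,y]\le0$. Then the form is nonpositive on the three-dimensional space $\PP_-\oplus\R y$. This space contains a nonzero function vanishing at $0$ and $T/2$, a contradiction. So $\LL$ is positive on $\mathcal X$, which proves the first claim. If $Av=\lambda v$ with $\lambda>0$, then pairing with $1$, $u$ and $\LL v$ gives $(v,1)=(v,u)=(\LL v,v)=0$. Hence $v\in\R u'$, and so $v=0$.

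In case (II), $[\cdot,\cdot]$ is positive definite on a plane $\PP_+\subset\PP$. Let $0\le\chi\le1$ be an even cutoff equal to $1$ near $0$. For $y=\chi(x/\delta)$ and small $\delta$,
\[
[y,y]=\frac1{\delta\,u''(0)^2}\int_\R\frac{\chi^2-1}{x^2}\,dx+O(\delta)<0 .
\]
With a similar bump at $T/2$, we get a plane on which the form is negative definite. Its projection along $\PP_+$ onto $\PP_+^\perp$ is again a negative definite plane. It meets $\PP^\perp$ nontrivially, since only one more linear condition is involved. So $\LL$ takes a negative value on $\mathcal X$.

For $v\in\mathcal X$, the mean zero primitive $\partial^{-1}v$ is odd and orthogonal to $u'$. Thus $n(v)=(\LL^{-1}\partial^{-1}v,\partial^{-1}v)$ is a positive definite compact form on the $H^1$ closure of $\mathcal X$. By compactness, $(v,v)\le\delta(v',v')+C_\delta n(v)$ for each $\delta>0$. Therefore $(\LL v,v)$ attains a negative minimum $-\lambda^2$ on $\{n=1\}$. The minimizer satisfies
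\[
\LL v-\lambda^2\partial^{-1}\LL^{-1}\partial^{-1}v\in\operatorname{span}(1,u).
\]
Applying $\partial\LL\partial$ gives $A^2v=\lambda^2v$. So one of $\pm\lambda$ is a periodic eigenvalue, and by reflection in $x$ both are.
\end{proof}

We now come to the main step. Suppose that $Q$ is positive definite, normalize the wave as in \eqref{density}, and join it to the harmonic wave by
\begin{equation}\label{homotopy}
g_\sigma=1-\sigma+\sigma g,\qquad0\le\sigma\le1 .
\end{equation}
By \eqref{linear}, the quartics are $Q_\sigma=(1-\sigma)Q_0+\sigma Q$. So all these waves are in case (III), and $Q_\sigma$ is positive definite for $\sigma>0$. The quantities $T$, $q$ and $\MM$ are continuous in $\sigma$. At $\sigma=0$ the multipliers are $e^{2\pi\zeta}$, where $\zeta^3+\zeta=\lambda$.

\begin{proposition}\label{disc}
If $Q$ is positive definite, then $\Delta$ has exactly two nonreal zeros. They are simple and have the form $\pm i\nu_*$, $\nu_*>0$. Moreover $\Delta(i\nu)<0$ for $0<\nu<\nu_*$, and $\Delta(i\nu)>0$ for $\nu>\nu_*$.
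\end{proposition}

\begin{proof}
\emph{Step 1: the total number of zeros.} Let $\Lambda_n=\big((2n+1)\pi/(\sqrt3\,T)\big)^3$, with $n$ large. By Lemma \ref{high},
\[
\Delta=\prod_{i<j}4\sinh^2\big(\tfrac12T(z_i-z_j)+o(1)\big).
\]
On $|\lambda|=\Lambda_n$ we have $|\frac12T(z_i-z_j)|=(n+\frac12)\pi$, and $\coth$ is uniformly bounded on circles of these radii. So the ratio of $\Delta$ to the same product without the $o(1)$ terms tends to $1$ there. That product is entire in $\lambda$. Its zeros are the points $(2\pi m/(\sqrt3\,T))^3$, $m\in\Z$, and all are double. By Rouch\'e's theorem, $\Delta$ has $4n+2$ zeros in $|\lambda|<\Lambda_n$.

\emph{Step 2: a rotation number.} Let $\lambda>0$ and $\sigma\in[0,1]$. Near $\lambda=0$ we have $D(\lambda,0)\sim\lambda^3\det B>0$. By Lemma \ref{coper}, $D(\lambda,0)>0$ for all $\lambda>0$. So the number of multipliers in $(1,\infty)$, with multiplicity, is odd. It equals one because $\det\MM=1$.

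The complementary invariant real plane depends continuously on $(\lambda,\sigma)$, and we orient it continuously. On this plane $\MM$ has positive determinant, so it induces an orientation preserving homeomorphism of the circle of rays. The Poincar\'e rotation number of this map, in $\R/2\pi\Z$, is continuous. It lifts to a continuous real function $\vartheta$ on $(0,\infty)\times[0,1]$. The two remaining multipliers have arguments $\pm\vartheta$, and therefore
\begin{equation}\label{sign}
\Delta<0\iff\vartheta\notin\pi\Z .
\end{equation}
At $\sigma=0$ the system has constant coefficients. We can choose the orientation and the lift so that $\vartheta(\lambda,0)=2\pi(1+\frac34\zeta_1^2)^{1/2}$, where $\zeta_1$ is the real root of $\zeta^3+\zeta=\lambda$. This tends to $2\pi$ as $\lambda\to0$, and equals $(n+\frac12)\pi+o(1)$ at $\Lambda_n$.

Uniformly in $\sigma$, all multipliers tend to $1$ as $\lambda\to0$, and $\cos\vartheta(\Lambda_n(\sigma),\sigma)\to0$ as $n\to\infty$ by Lemma \ref{high}. Continuity in $\sigma$ gives, for every $\sigma$ and all large $n$,
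\[
\vartheta(0^+,\sigma)=2\pi,\qquad n\pi<\vartheta(\Lambda_n(\sigma),\sigma)<(n+1)\pi .
\]

\emph{Step 3: the real zeros.} Take $\sigma=1$. By Lemma \ref{low}, $\Delta\sim\lambda^6\prod_{i<j}(\beta_i-\beta_j)^2$ at the origin. So the origin is a zero of order six, and $\Delta>0$ just to its right. On $(0,\Lambda_n)$ the function $\vartheta$ takes in succession the values $\frac52\pi,3\pi,\frac72\pi,\dots,n\pi$. By \eqref{sign}, $\Delta$ is alternately negative and nonnegative at these points, and it is negative at $\Lambda_n$. This gives one zero before the first point, and at least two zeros, with multiplicity, for each of the values $3\pi,\dots,n\pi$. Hence there are at least $2n-3$ zeros in $(0,\Lambda_n)$. Since $\Delta$ is even, the number of nonreal zeros in the disk is at most
\[
4n+2-6-2(2n-3)=2 .
\]
Finally, $\Delta(i\nu)$ is negative for small $\nu>0$, by the expansion at the origin, and positive for large $\nu$, by Lemma \ref{high}. The proposition follows.
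\end{proof}

\begin{proposition}\label{simple}
If $Q$ is positive definite, then for every $\kappa\in[0,2\pi)$ all zeros of $D(\cdot,\kappa)$ are imaginary. They are simple, except for a triple zero at $\lambda=0$ when $\kappa=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the multipliers at $\lambda=i\nu$, $\nu\geq0$.} We use \eqref{homotopy} again. At $\sigma=0$ the multipliers are $e^{2\pi i\xi}$ with $\xi-\xi^3=\nu$. For $\nu\le\nu_*(0):=2/\sqrt{27}$ there are three real roots $\xi_-<\xi_0\le\xi_+$, and for larger $\nu$ only $\xi_-$ is real. At $\nu_*(0)$ we have $\xi_0=\xi_+=\xi_-+\sqrt3$, so $\Delta$ has a simple zero there. By Proposition \ref{disc} and Hurwitz's theorem, $\nu_*(\sigma)$ is continuous on $[0,1]$.

For $0\le\nu\le\nu_*(\sigma)$ the multipliers are unimodular with product $1$. They can be written uniquely, and hence continuously, as $e^{i\kappa_j}$ with
\[
\kappa_1\le\kappa_2\le\kappa_3\le\kappa_1+2\pi,\qquad\kappa_1+\kappa_2+\kappa_3=0 .
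\]
All $\kappa_j$ vanish at $\nu=0$. At $\sigma=0$ we have $(\kappa_1,\kappa_2,\kappa_3)=2\pi(\xi_+-1,\xi_-+1,\xi_0)$, because $\xi_+-\xi_-=(4-3\xi_0^2)^{1/2}\le2$.

At $\nu_*(\sigma)$ exactly one of the three inequalities is an equality, since a triple multiplier would give a multiple zero of $\Delta$. By connectedness it is the same one for all $\sigma$. From $\sigma=0$ we read off
\begin{equation}\label{arch}
\kappa_3(\nu_*)=\kappa_1(\nu_*)+2\pi .
\end{equation}
Thus $e^{i\kappa_2}$ is a simple multiplier at $\nu_*$, and by symmetry it stays on the unit circle nearby. So $\kappa_2$ extends continuously to $[0,\infty)\times[0,1]$ as an argument of the only unimodular multiplier for $\nu>\nu_*$. By Lemma \ref{high}, $\kappa_2+T\nu^{1/3}$ converges uniformly to an element of $2\pi\Z$, which cannot depend on $\sigma$. Evaluating at $\sigma=0$ gives
\begin{equation}\label{tail}
\kappa_2(\nu)=-T\nu^{1/3}+2\pi+o(1).
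\end{equation}

\emph{Step 2: counting eigenvalues.} Take $\sigma=1$ and fix $\kappa$. Let $r$ be large, with $Tr$ at a fixed positive distance from $\pm\kappa+2\pi\Z$. Let $N_\pm$ be the number of points of $\pm\kappa+2\pi\Z$ in $(-Tr,0)$. By Lemma \ref{high}, the ratio of $D$ to $\prod_j(e^{Tz_j}-e^{i\kappa})$ tends to $1$ on $|\lambda|=r^3$. The zeros of this product are the simple zeros $(i(\kappa+2\pi m)/T)^3$, $m\in\Z$. So in $|\lambda|<r^3$ the function $D(\cdot,\kappa)$ has $N_++N_-$ zeros if $\kappa\ne0$, and $N_++N_-+1$ zeros if $\kappa=0$.

By \eqref{tail}, $e^{i\kappa_2(\nu)}=e^{i\kappa}$ for at least $N_+-1$ values $\nu\in(0,r^3)$. By \eqref{arch}, the ranges of $\kappa_3$ and $\kappa_1+2\pi$ on $(0,\nu_*]$ together cover $(0,2\pi)$. If $\kappa\neq0$ this gives one more value of $\nu$. It is distinct from the others, because $e^{i\kappa_2}$ is a simple multiplier for all $\nu>0$. By conjugation, the same counts hold for $\nu<0$ with $N_-$ in place of $N_+$.

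For $\kappa\neq0$ we have found $N_++N_-$ distinct imaginary zeros. For $\kappa=0$ we have found $N_++N_--2$, in addition to the triple zero at the origin. In both cases these exhaust the zeros in the disk.
\end{proof}

We can now state the first main result.

\begin{thm}\label{spectral}
Let $f$ be smooth and let $u$ be any periodic traveling wave of \eqref{gkdv}. Then $u$ is spectrally stable if and only if $Q(s)\ge0$ for all $s\in\R$. More precisely:
\begin{itemize}
\item[(a)] If $Q$ changes sign, the Whitham system is not hyperbolic and there is nonimaginary spectrum arbitrarily close to the origin.
\item[(b)] If $Q\le0$, the Whitham system is hyperbolic but $A$ has a positive $T$-periodic eigenvalue.
\item[(c)] If $Q\ge0$, the wave is spectrally stable, the Whitham system is hyperbolic, and $\{T,M,P\}_{a,E,c}>0$. The system is strictly hyperbolic exactly when $Q$ is positive definite. In that case all nonzero roots of $D(\cdot,\kappa)$ are simple, for every real $\kappa$.
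\end{itemize}
\end{thm}

\begin{proof}
In case (a), $B$ has a simple nonreal eigenvalue $\beta$, which continues to an analytic eigenvalue $\beta(\lambda)$ of $B(\lambda)$. Solving $1+\lambda\beta(\lambda)=e^{i\kappa}$ gives the spectral curve $\lambda=i\kappa/\beta+O(\kappa^2)$. Part (b) follows from Lemmas \ref{cases} and \ref{coper}.

For (c), by Lemma \ref{cases} and Proposition \ref{simple} it remains to prove stability when $Q\ge0$ is not definite. Replace $g$ by $g+\delta u^2$, $\delta>0$. By \eqref{linear}, this adds to $Q$ the positive definite quartic $\delta(\ell_0(u^2)s^4+6\ell_0(u^4)s^2+\ell_0(u^6))$. So the perturbed Evans functions have only imaginary zeros. Since $D(\cdot,\kappa)\not\equiv0$ by Lemma \ref{high}, Hurwitz's theorem gives the same at $\delta=0$.
\end{proof}

If $T_E>0$, case (b) is excluded, and hyperbolicity of the Whitham system is equivalent to spectral stability. Case (b) does occur: take $g=1+C(1-u^2)$ with $C$ large.

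\begin{corr}\label{concave}
Let $G(u)=(E-V(u))/((u-u_-)(u_+-u))$. If $\sqrt G$ is concave on $[u_-,u_+]$, the wave is spectrally stable. If in addition $\sqrt G$ is not affine, $Q$ is positive definite. Both conditions hold if $f'''\le0$ and $f$ is not affine on $[u_-,u_+]$.
\end{corr}

\begin{proof}
In the normalization \eqref{density}, $m=g^{-1/3}$ is a positive multiple of $\sqrt G$. For affine $e$,
\[
(ge^4)''=12e^2(e'm-em')^2m^{-5}-3e^4m''m^{-4}.
\]
With \eqref{linear}, this proves the first two claims. Next, $G$ is the second divided difference of $V$ at $u_-,u,u_+$, so $G''(u)$ is a value of $f'''/12$ on $[u_-,u_+]$. Also $(\sqrt G)''$ has the sign of $2GG''-G'^2$. If $f'''\le0$, this is nonpositive. It vanishes identically only if $G$ is constant, that is, only if $f$ is affine.
\end{proof}

The corollary covers all periodic waves of KdV and of the defocusing equations $f(u)=-u^{2n+1}$, $n\ge1$, which are not integrable for $n\geq2$. At zero amplitude, $36(G'^2-2GG'')$ becomes $(f'')^2-3f'''(f'-c)$, in agreement with the Benjamin--Feir index of \cite{ARS}.

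\section{Slow Modulation Approximation}\label{s:slow}

Let $\mathcal O\subset\R^3$ be an open set parametrizing a smooth family of spectrally stable waves at which the Whitham system is strictly hyperbolic. By Theorem \ref{spectral}, this means that $Q$ is positive definite on $\mathcal O$. Let $U(\theta;w)=u(T\theta;w)$ be the $1$-periodic profile.

Fix $\tau_*>0$. Let $\HH$ be the space of smooth functions of $(\tau,X)\in[0,\tau_*]\times\R$, and possibly of $\theta\in\R/\Z$, which are bounded in $L^2$ uniformly in $\tau$, together with each of their derivatives. We assume:
\begin{itemize}
\item[(H)] $w(\tau,X)$ is a smooth solution of \eqref{whitham} on $[0,\tau_*]\times\R$, with values in a compact set $\mathcal W\subset\mathcal O$, and $w_X\in\HH$.
\end{itemize}
Choose $\phi_0$ with $\partial_X\phi_0=k$ and $\partial_\tau\phi_0=kc$. We look for an approximate solution
\begin{equation}\label{ansatz}
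u_N(t,x)=U^\eps(\eps t,\eps x,\theta^\eps),\qquad U^\eps=\sum_{n<N}\eps^nU_n,\qquad \theta^\eps=\frac1\eps\sum_{n<N}\eps^n\phi_n(\eps t,\eps x),
\end{equation}
with $U_0=U(\theta;w)$. Put $k^\eps=\sum\eps^n\partial_X\phi_n$, $\omega^\eps=\sum\eps^n\partial_\tau\phi_n$ and $\DD=k^\eps\partial_\theta+\eps\partial_X$. The residual of $u_N$ in \eqref{gkdv} is $r=\mathcal F(\eps t,\eps x,\theta^\eps)$, where
\[
\mathcal F=\omega^\eps U^\eps_\theta+\eps U^\eps_\tau-\DD\big(\DD^2U^\eps+f(U^\eps)\big).
\]

\begin{lemma}\label{wkb}
There are $U_n,\phi_n\in\HH$, $n\ge1$, with $\phi_1=0$, such that $\mathcal F=O(\eps^N)$ in $\HH$ for every $N\ge1$.
\end{lemma}

\begin{proof}
The periodic kernel of $\LL$ is spanned by $u'$. Indeed, a kernel element has constant Wronskian $y$, and $0=[y,1]=-yT_E$ by \eqref{gs}, where $T_E>0$. So $\LL$ has an inverse on the orthogonal complement of $u'$, smooth in $w$.

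Treat $(U^\eps,k^\eps,\omega^\eps)$ as independent unknowns, and set
\begin{align*}
\mathcal C={}&\partial_\tau\int_0^1\big(k^\eps,\ U^\eps,\ (U^\eps)^2\big)d\theta\\
&-\partial_X\int_0^1\Big(\omega^\eps,\ \DD^2U^\eps+f(U^\eps),\ 2U^\eps\big(\DD^2U^\eps+f(U^\eps)\big)-(\DD U^\eps)^2-2F(U^\eps)\Big)d\theta .
\end{align*}
Since $\DD$ is a derivation, we have the exact identities
\begin{equation}\label{avg}
\int_0^1\mathcal F\,d\theta=\eps\,\mathcal C_2,\qquad 2\int_0^1U^\eps\mathcal F\,d\theta=\eps\,\mathcal C_3 .
\end{equation}
For $(U_0,k,kc)$ and $\eps=0$, the two integrals in $\mathcal C$ equal $\mathbf m(w)$ and $\mathbf j(w)$, by \eqref{quad}. So this choice gives $\mathcal F,\mathcal C=O(\eps)$.

Suppose that polynomials in $\eps$ of degree less than $n$ give $\mathcal F,\mathcal C=O(\eps^n)$. By \eqref{avg}, the coefficient $\mathcal F_n$ of $\eps^n$ in $\mathcal F$ is orthogonal to $1$ and $U_0$. So $\tilde U=-k^{-1}\LL^{-1}\partial_\theta^{-1}\mathcal F_n$ is well defined, with $\LL$ written in the variable $\theta$. Add to the unknowns
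\[
\eps^n\big\{(\tilde U,0,0)+w_n\cdot\nabla_w(U,k,kc)\big\}.
\]
At $\eps=0$ the derivative of $\mathcal F$ with respect to $U^\eps$ is $k\partial_\theta\LL$, and the second term is tangent to the family of exact profiles. Hence $\mathcal F=O(\eps^{n+1})$ for any $w_n(\tau,X)$. The coefficient of $\eps^n$ in $\mathcal C$ becomes
\[
\partial_\tau(\mathbf m'(w)w_n)-\partial_X(\mathbf j'(w)w_n)+\text{known terms}.
\]
We cancel it by solving this linear, uniformly strictly hyperbolic system with $w_n(0)=0$. Every term in the sources and Taylor remainders contains a derivative of $w$ or a corrector, so it lies in $\HH$. Hence $w_n\in\HH$, and the induction continues.

The component $\mathcal C_1$ is a polynomial in $\eps$ all of whose coefficients have been cancelled. So we may take $\phi_n=\int_0^\tau\omega_n$, where $\omega_n$ is the coefficient of $\eps^n$ in $\omega^\eps$. For $n=1$, $\mathcal F_1$ is even in $\theta$ and $\tilde U$ is odd. The known terms then come from integrals of odd functions, and vanish. Thus $w_1=0$ and $\phi_1=0$.
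\end{proof}

To estimate the error we separate out a phase modulation. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\R)$. Let $Z(x)$ be real and bounded with all its derivatives, with $\int_x^{x+l}Z^2$ bounded below by a positive constant for some fixed $l$. Given $v$, set
\[
\psi(x)=\int_{-\infty}^x\exp\Big(-\int_{x'}^xZ^2\Big)Z(x')v(x')\,dx',\qquad z=v-\psi Z .
\]
The kernel decays exponentially, and
\begin{equation}\label{split}
v=\psi Z+z,\qquad \psi_x=Zz,\qquad \|\psi\|+\|z\|\le C\|v\| .
\end{equation}
We first build a conserved energy for a single wave, with $Z=Tu'$.

\begin{lemma}\label{frozen}
There are $c_0>0$ and a smooth real function $\mathsf K(w;\theta,\theta')$ with the following properties. It is symmetric in $(\theta,\theta')$ and compactly supported in $w\in\mathcal O$, and all its derivatives are $O((1+|\theta-\theta'|)^{-n})$ for every $n$. For $w\in\mathcal W$, the operator $K_w$ with kernel $\mathsf K(w;kx,kx')$ satisfies
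\[
K_wA+A^*K_w=0,\qquad K_wu'=0,\qquad\langle(\LL+K_w)v,v\rangle\ge c_0\|z\|^2
\]
for all real $v\in C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
We use the following fact. Suppose a bounded Hermitian form on a Hilbert space is coercive modulo a compact form, and is positive definite on the common kernel of bounded functionals $l_1,l_2,\dots$. Then adding $n\sum_{j\le n}|l_j|^2$ makes it coercive for large $n$. Otherwise there would be unit vectors $v_n$ on which the sum is at most $1/n$. A weak limit lies in the common kernel and the form is nonpositive on it. So the limit is zero, which contradicts coercivity modulo a compact form.

Let $H_\kappa$ be the space of $v\in H^1_{\rm loc}$ with $v(x+T)=e^{i\kappa}v(x)$. The map $v\mapsto z$ acts on $H_\kappa$, with $(z,z)\le C(v,v)$. We claim that, near each point of $\mathcal W\times\R/2\pi\Z$, there are $c_1>0$ and finitely many $\varphi_j\in H_\kappa$, smooth in $(w,\kappa,x)$, such that
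\begin{equation}\label{fiber}
A^*\varphi_j\in i\R\,\varphi_j,\qquad(\LL v,v)+\sum_j|(v,\varphi_j)|^2\ge c_1(z,z)\quad\text{on }H_\kappa,
\end{equation}
and such that $(u',\varphi_j)=0$ whenever $\kappa=0$.

At a point with $\kappa\ne0$, the eigenvalues of $A^*=-\partial^3-q\partial$ are simple and imaginary by Proposition \ref{simple}. Its eigenfunctions are complete, by Keldysh's theorem \cite[Ch.~V, \S10]{GK}: if $H_0$ is self-adjoint with trace class inverse and $H_1H_0^{-1}$ is compact, then the root vectors of $H_0+H_1$ are complete. By the fact above, suitable multiples of finitely many eigenfunctions make the form in \eqref{fiber} coercive in $H^1$. They continue smoothly in $(w,\kappa)$, and coercivity persists on a neighborhood that avoids $\kappa=0$.

Near a point with $\kappa=0$, the matrix $B(\lambda)$ has simple nonzero eigenvalues $\beta_j(\lambda)$, with eigenvectors $p_j$. The equations $1+\lambda\beta_j(\lambda)=e^{i\kappa}$ define smooth functions $\lambda_j(w,\kappa)$, which are imaginary by Proposition \ref{simple}. Let $y_j,h_j\in H_\kappa$ be the functions attached to $(p_j,\lambda_j)$ in the proof of Lemma \ref{low}. They are smooth across $\kappa=0$, and $A^*h_j=\LL h_j'=-\lambda_jh_j$. By \eqref{yh}, $(u',h_j)=0$ at $\kappa=0$.

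Write $v=e^{ik\kappa x}(\zeta u'+\tilde v)$, with $\zeta\in\C$ and $\tilde v$ periodic and orthogonal to $u'$. Put $\eta=-ik\kappa\zeta$. Using $\LL u'=0$ and $y_j'=u'h_j$, we find
\begin{align*}
(\LL v,v)&=|\eta|^2(u',u')+4\operatorname{Re}(\eta u'',\tilde v)+\big(\LL(e^{ik\kappa x}\tilde v),e^{ik\kappa x}\tilde v\big),\\
(v,h_j)&=\eta\,(e^{ik\kappa x},y_j)+(e^{ik\kappa x}\tilde v,h_j).
\end{align*}
Regard the right sides as functions of independent variables $(\eta,\tilde v)$. They are continuous in $(w,\kappa)$, including at $\kappa=0$, once we rescale the period and identify nearby spaces $\{u'\}^\perp$ by orthogonal projection.

The $p_j$ span $\PP$. So by \eqref{yh}, at $\kappa=0$ the common kernel of the three functionals is given by $\eta\int_0^Tp(u)+\int_0^T\tilde v\,p'(u)=0$ for all $p\in\PP$. This says that $\eta=0$ and $\tilde v\perp1,u$. There the form is positive definite, by Lemma \ref{coper}. Hence, with $\varphi_j$ large multiples of $h_j$, the form in \eqref{fiber} controls $|\eta|^2+(\tilde v,\tilde v)$ near the given point. This controls $(z,z)$, because $v=e^{ik\kappa x}Z$ has $\psi=e^{ik\kappa x}+O(\kappa)$ and so $z=O(\kappa)$. The claim is proved.

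Take a finite smooth partition of unity $\chi_m(w,\kappa)\ge0$ on $\mathcal W\times\R/2\pi\Z$, subordinate to these neighborhoods, with corresponding families $\varphi_{mj}$. Define the kernel of $K_w$ to be
\[
\operatorname{Re}\frac1{2\pi}\int_0^{2\pi}\sum_{m,j}\chi_m\,\varphi_{mj}(x)\overline{\varphi_{mj}(x')}\,d\kappa .
\]
Shifting $x$ or $x'$ by multiples of $T$ produces Fourier coefficients of a smooth periodic function of $\kappa$. This gives the decay. Summing these coefficients expresses $K_wu'$ through the numbers $(u',\varphi_{mj})$ at $\kappa=0$, so $K_wu'=0$. Since the eigenvalues are imaginary, $A^*_x+A^*_{x'}$ annihilates the kernel, which is the first identity. Finally, apply \eqref{fiber} to the Bloch components $\sum_ne^{-in\kappa}v(\cdot+nT)$ and integrate in $\kappa$. Parseval's identity gives the lower bound.
\end{proof}

We now let this energy vary with the wave. Fix $N\ge3$, and put $b=f'(u_N)$ and $A_Nv=v_{xxx}+(bv)_x$. Constants below are independent of $\eps$.

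\begin{proposition}\label{energy}
For small $\eps$, every real solution $v\in C^1([0,t_1];H^\infty(\R))$ of $v_t=A_Nv+\Phi$, with $t_1\le\tau_*/\eps$, satisfies
\[
\|v(t)\|_{H^1}\le\frac C\eps\Big(\|v(0)\|_{H^1}+\int_0^t\|\Phi\|_{H^1}\,dt'\Big).
\]
\end{proposition}

\begin{proof}
We use \eqref{split} with $Z=U^\eps_\theta(\eps t,\eps x,\theta^\eps)$. Differentiating $\mathcal F$ in $\theta$ shows that
\begin{equation}\label{Zeq}
Z_t-A_NZ=O(\eps^N)
\end{equation}
uniformly, with all derivatives.

\emph{Step 1: an identity.} Consider real symmetric operators $S=-\partial_x\alpha\partial_x+\beta+K$, where $K$ has a smooth kernel. We write $S=O(\delta)$ if $\alpha,\beta$ and all their $(t,x)$ derivatives are $O(\delta)$, and the kernel and all its derivatives are $O(\delta(1+|x-x'|)^{-n})$ for every $n$. Expanding $v=\psi Z+z$ and using $\psi_x=Zz$ gives
\begin{equation}\label{ident}
\langle Sv,v\rangle=\langle SZ,\psi^2Z+2\psi z\rangle+\BB_S(z),
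\end{equation}
where, with $\Psi=\psi(x')-\psi(x)=\int_x^{x'}Zz$,
\begin{align*}
\BB_S(z)={}&\langle Sz,z\rangle+\int\alpha\,(2Z^2zz_x-2ZZ_xz^2+Z^4z^2)\,dx\\
&+\iint K(x,x')Z(x')\big(2z(x)\Psi-\tfrac12Z(x)\Psi^2\big)\,dx\,dx' .
\end{align*}
By integration by parts and Fubini's theorem,
\begin{equation}\label{Bform}
\BB_S(z)=\int(\alpha z_x^2+\tilde\beta z^2)\,dx+\iint\tilde K(x,x')z(x)z(x')\,dx\,dx'.
\end{equation}
If $S=O(\delta)$, then $\tilde\beta=O(\delta)$ and $\tilde K=O(\delta(1+|x-x'|)^{-n})$. In particular $|\BB_S(z)|\le C\delta\|z\|_{H^1}^2$.

\emph{Step 2: freezing coefficients.} Let $c$ stand for $c(\eps t,\eps x)$, and define
\[
S_0=-\partial_x^2-b+c+K,\qquad K(x,x')=\mathsf K\Big(w\big(\eps t,\eps\tfrac{x+x'}2\big);\theta^\eps(t,x),\theta^\eps(t,x')\Big).
\]
Since $\theta^\eps_x$ has a positive lower bound, $S_0=O(1)$. The operator $R_0=\partial_tS_0+S_0A_N+A_N^*S_0$ is of the type in Step 1, with
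\[
\alpha=3c_x,\qquad\beta=c_t-c_{xxx}-bc_x+cb_x-b_t,\qquad\text{and kernel}\quad(\partial_t+A^*_{N,x}+A^*_{N,x'})K .
\]
To \emph{freeze} at $(t_0,x_0)$, replace $w$ by $w_0=w(\eps t_0,\eps x_0)$, $U^\eps$ by $U(\cdot\,;w_0)$, and $\theta^\eps$ by
\[
\theta^\eps(t_0,x_0)+k(w_0)\big(x-x_0+c(w_0)(t-t_0)\big).
\]
At $t=t_0$ this changes $b,c,Z$ and their derivatives by $O(\eps(1+|x-x_0|)^2)$. It changes $K$ and its derivatives by the same amount times $(1+|x-x'|)^{-n}$. This follows from the mean value theorem, since both phases increase at a rate bounded below.

The frozen objects are those of an exact traveling wave. For them $S_0Z=0$ and $R_0=0$, by Lemma \ref{frozen}. They also satisfy $b_xZ^2=((b-c)Z^2+Z_x^2)_x$, because $\LL u'=0$. Evaluating at the arbitrary point $(t_0,x_0)$, we conclude that
\begin{equation}\label{small}
d:=S_0Z=O(\eps),\qquad R_0=O(\eps),\qquad b_xZ^2=\big((b-c)Z^2+Z_x^2\big)_x+O(\eps),
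\end{equation}
with all derivatives.

\emph{Step 3: coercivity.} The frozen version of $\BB_{S_0}(z)$ is at least $c_0\|z\|^2$ for all $z\in H^1$. Indeed, if $z\in C_c^\infty$ and $\int Zz=0$, apply Lemma \ref{frozen} and \eqref{ident} to $v=z+Z\int_{-\infty}^xZz$. Such $z$ are dense in $H^1$, because a nonzero periodic function is not in $H^{-1}(\R)$.

Let $\chi\in C_c^\infty$ with $\int\chi^2=1$, and put $\chi_{x_0}=L^{-1/2}\chi((\cdot-x_0)/L)$. Then
\[
\int\chi_{x_0}(x)\chi_{x_0}(x')\,dx_0=1+O(|x-x'|^2/L^2).
\]
So \eqref{Bform}, with $\alpha=1$, gives
\[
\BB_{S_0}(z)=\int\BB_{S_0}(\chi_{x_0}z)\,dx_0+O(L^{-2})\|z\|^2 .
\]
Freezing at $(t,x_0)$ changes the integrand by at most $C_L\eps\|\chi_{x_0}z\|^2$. Taking $L$ large and then $\eps$ small, we get $\BB_{S_0}(z)\ge\frac12c_0\|z\|^2$. Also $\BB_{S_0}(z)\ge\|z_x\|^2-C\|z\|^2$. Hence $\BB_{S_0}(z)\ge C^{-1}\|z\|_{H^1}^2$.

\emph{Step 4: a correction.} Let $\varrho(x)=e^{-x^2}$ and $\Gamma v=(\varrho*(Zv))/(\varrho*Z^2)$, so that $\Gamma Z=1$. With functions acting by multiplication, set
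\[
S=S_0-d\,\Gamma-\Gamma^*d+\Gamma^*dZ\,\Gamma,\qquad R=\partial_tS+SA_N+A_N^*S .
\]
Then $SZ=0$ exactly, and $S-S_0$ is a symmetric integral operator that is $O(\eps)$. So $R=O(\eps)$. Moreover $RZ=-S(Z_t-A_NZ)=O(\eps^N)$ by \eqref{Zeq}. From \eqref{ident} and Step 3 we obtain
\[
\langle Sv,v\rangle\ge C^{-1}\|z\|_{H^1}^2,\qquad|\langle Rv,v\rangle|\le C\eps\|z\|_{H^1}^2+C\eps^N\|v\|^2 .
\]

\emph{Step 5: the estimate.} We have $2\langle A_Nv,v\rangle=\int b_xv^2$ and $v^2=\psi^2Z^2+z(v+\psi Z)$. The last relation in \eqref{small} and an integration by parts give
\[
|\langle A_Nv,v\rangle|\le C\big(\|z\|\,\|v\|+\eps\|v\|^2\big).
\]
Let $\mathcal E(v)=\langle Sv,v\rangle+\eps^2\|v\|^2$. By \eqref{split}, $C^{-1}\eps^2\|v\|_{H^1}^2\le\mathcal E(v)\le C\|v\|_{H^1}^2$. The preceding bounds and the Cauchy--Schwarz inequality for $\mathcal E$ yield
\[
\frac d{dt}\mathcal E(v)\le C\eps\,\mathcal E(v)+C\,\mathcal E(v)^{1/2}\|\Phi\|_{H^1}.
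\]
Since $\eps t\le\tau_*$, Gronwall's inequality completes the proof.
\end{proof}

This brings us to the second main result.

\begin{thm}\label{nonlinear}
Let $f$ be smooth, assume {\rm(H)}, and let $N\ge8$. Let $u_N$ be given by \eqref{ansatz} and Lemma \ref{wkb}. There are $C,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and every $v_0\in H^\infty(\R)$ with $\|v_0\|_{H^2}\le\eps^6$. Equation \eqref{gkdv} has a unique solution $u^\eps\in u_N+C([0,\tau_*/\eps];H^\infty)$ with $u^\eps(0)=u_N(0)+v_0$, and
\[
\sup_{0\le t\le\tau_*/\eps}\|u^\eps(t)-u_N(t)\|_{H^2}\le C\eps^{-2}\big(\|v_0\|_{H^2}+\eps^{N-3/2}\big).
\]
In particular,
\[
\sup_{0\le t\le\tau_*/\eps}\ \sup_{x\in\R}\ \Big|u^\eps(t,x)-U\Big(\frac{\phi_0(\eps t,\eps x)}\eps;\,w(\eps t,\eps x)\Big)\Big|\le C\eps .
\]
\end{thm}

\begin{proof}
The difference $v=u^\eps-u_N$ must solve
\[
v_t=A_Nv+\mathcal N(v)_x-r,\qquad\mathcal N(v)=f(u_N+v)-f(u_N)-bv .
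\]
By Lemma \ref{wkb}, $\|r\|_{H^m}\le C_m\eps^{N-1/2}$. Since $u_N$ is bounded with all its derivatives, the usual estimates
\[
\tfrac d{dt}\|v\|_{H^m}\le C_m(\|v\|_{W^{1,\infty}})\|v\|_{H^m}+\|r\|_{H^m}
\]
hold. The classical energy method \cite{BS,K} therefore gives a unique smooth solution, which continues as long as $\|v\|_{H^2}$ stays bounded.

Let $m_j(t)=\sup_{[0,t]}\|v\|_{H^j}$ and $\delta=\|v_0\|_{H^2}+\eps^{N-3/2}\le2\eps^6$. While $m_2\le1$ we have $\|\mathcal N(v)\|_{H^2}\le Cm_2^2$, so Proposition \ref{energy} gives
\[
m_1\le C\eps^{-1}(\delta+\eps^{-1}m_2^2).
\]
To recover the second derivative we use a modified energy, as in \cite{K}. Integration by parts gives
\[
\frac d{dt}\int v_{xx}^2=5\int b_xv_{xx}^2+I_1,\qquad\frac d{dt}\int bv_x^2=3\int b_xv_{xx}^2+I_2,
\]
with $|I_1|+|I_2|\le Cm_2(m_1+m_2^2+\|r\|_{H^2})$. Here the nonlinear term $\int(f'(u_N+v)-b)v_{xx}v_{xxx}$ has been integrated by parts once. The leading terms cancel in $\int(v_{xx}^2-\frac53bv_x^2)$. Integrating in time, we find
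\[
m_2\le C(\delta+\eps^{-1}m_1+\eps^{-1}m_2^2)\le C_1(\eps^{-2}\delta+\eps^{-3}m_2^2).
\]
Since $\eps^{-5}\delta\le2\eps$, a continuity argument gives $m_2\le2C_1\eps^{-2}\delta$ on $[0,\tau_*/\eps]$ for small $\eps$. This proves existence and the first estimate. The second follows from Sobolev's inequality, because $\phi_1=0$ and all the correctors are bounded.
\end{proof}

Combining Theorem \ref{nonlinear} with Corollary \ref{concave} gives a result with no spectral hypothesis.

\begin{corr}
Suppose that $f'''\le0$ and that $f$ is affine on no interval, as for $f(u)=u^2$ and $f(u)=-u^{2n+1}$, $n\geq1$. Then Theorem \ref{nonlinear} holds with $\mathcal O$ any smooth family of periodic waves.
\end{corr}

\section{Discussion and open problems}\label{s:disc}

By Theorem \ref{spectral}, the five numbers $T_E,M_E,P_E,P_a,P_c$ that enter the Whitham system decide the spectral stability of every periodic wave of \eqref{gkdv}. The nondegeneracy condition of \cite{JZ} turns out to be a consequence of stability. Theorem \ref{nonlinear} answers the question raised in \cite{JZ} about the limit $\eps\to0$, for smooth modulations of stable, strictly hyperbolic waves. Some stability hypothesis is needed in Proposition \ref{energy}: if $Q$ takes a negative value, the linearized flow grows exponentially even for constant $w$.

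Several questions are not settled here. Theorem \ref{nonlinear} omits the borderline stable waves, for which $Q$ is nonnegative but not definite and two characteristic speeds coincide. It requires initial data close to the corrected approximation, and we do not expect the threshold $\eps^6$ to be optimal. It also gives no information after the Whitham solution forms a singularity, or where the amplitude or the wavenumber tends to zero, as at the edges of a dispersive shock.

Finally, the count in Proposition \ref{disc} uses that the spectral problem has order three. It would be interesting to know whether a criterion like \eqref{crit} holds for other equations with this feature, such as the generalized Benjamin--Bona--Mahony equation.

\begin{thebibliography}{BrJK}\small
\bibitem[ARS]{ARS} C. Audiard, L. M. Rodrigues, C. Sun, \emph{Linear asymptotic stability of small-amplitude periodic waves of the generalized Korteweg--de Vries equations}, arXiv:2306.00376.
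\bibitem[BK]{BK} A. Badanin, E. Korotyaev, \emph{Spectral asymptotics for the third order operator with periodic coefficients}, arXiv:1112.4973.
\bibitem[BMR]{BMR} S. Benzoni-Gavage, C. Mietka, L. M. Rodrigues, \emph{Co-periodic stability of periodic waves in some Hamiltonian PDEs}, Nonlinearity 29 (2016).
\bibitem[BNR]{BNR} S. Benzoni-Gavage, P. Noble, L. M. Rodrigues, \emph{Slow modulations of periodic waves in Hamiltonian PDEs, with application to capillary fluids}, J. Nonlinear Sci. 24 (2014).
\bibitem[BS]{BS} J. L. Bona, R. Smith, \emph{The initial-value problem for the Korteweg-de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975).
\bibitem[BD]{BD} N. Bottman, B. Deconinck, \emph{KdV cnoidal waves are spectrally stable}, Discrete Contin. Dyn. Syst. 25 (2009).
\bibitem[BKZ]{BKZ} T. J. Bridges, A. Kostianko, S. Zelik, \emph{Validity of the hyperbolic Whitham modulation equations in Sobolev spaces}, arXiv:2005.10564.
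\bibitem[BHM]{BHM} J. C. Bronski, V. M. Hur, R. Marangell, \emph{Floquet theory and stability analysis for Hamiltonian PDEs}, arXiv:2309.03962.
\bibitem[BrJ]{BrJ} J. C. Bronski, M. A. Johnson, \emph{The modulational instability for a generalized Korteweg-de Vries equation}, arXiv:0809.4402.
\bibitem[BrJK]{BrJK} J. C. Bronski, M. A. Johnson, T. Kapitula, \emph{An index theorem for the stability of periodic traveling waves of KdV type}, arXiv:0907.4331.
\bibitem[BdR]{BdR} E. Bukieda, B. de Rijk, \emph{Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations}, arXiv:2607.08401.
\bibitem[DN]{DN} B. Deconinck, M. Nivala, \emph{The stability analysis of the periodic traveling wave solutions of the mKdV equation}, Stud. Appl. Math. 126 (2011).
\bibitem[DVZ]{DVZ} P. Deift, S. Venakides, X. Zhou, \emph{New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems}, Int. Math. Res. Not. (1997).
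\bibitem[DS]{DS} W.-P. D\"ull, G. Schneider, \emph{Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation}, J. Nonlinear Sci. 19 (2009).
\bibitem[G]{G} R. A. Gardner, \emph{On the structure of the spectra of periodic travelling waves}, J. Math. Pures Appl. 72 (1993).
\bibitem[GK]{GK} I. C. Gohberg, M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., 1969.
\bibitem[GG]{GG} E. Grenier, O. Gu\`es, \emph{Boundary layers for viscous perturbations of noncharacteristic quasilinear hyperbolic problems}, J. Differential Equations 143 (1998).
\bibitem[HK]{HK} M. Haragus, T. Kapitula, \emph{On the spectra of periodic waves for infinite-dimensional Hamiltonian systems}, Phys. D 237 (2008).
\bibitem[JZ]{JZ} M. A. Johnson, K. Zumbrun, \emph{Rigorous justification of the Whitham modulation equations for the generalized Korteweg-de Vries equation}, arXiv:0910.1617.
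\bibitem[JZB]{JZB} M. A. Johnson, K. Zumbrun, J. C. Bronski, \emph{On the modulation equations and stability of periodic gKdV waves via Bloch decompositions}, arXiv:1003.3282.
\bibitem[K]{K} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg-de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem[LL]{LL} P. D. Lax, C. D. Levermore, \emph{The small dispersion limit of the Korteweg-de Vries equation I--III}, Comm. Pure Appl. Math. 36 (1983).
\bibitem[McK]{McK} H. P. McKean, \emph{Boussinesq's equation on the circle}, Comm. Pure Appl. Math. 34 (1981).
\bibitem[R]{R} L. M. Rodrigues, \emph{Linear asymptotic stability and modulation behavior near periodic waves of the Korteweg--de Vries equation}, J. Funct. Anal. 274 (2018).
\bibitem[W]{W} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
\end{thebibliography}

\end{document}
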